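\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\def\D{\mathbb{D}}\def\X{\mathcal{X}}\def\Y{\mathcal{Y}}\def\A{\mathcal{A}}
\def\la{\lambda}\def\eps{\varepsilon}\def\one{{\bf 1}}
\def\<{\langle}\def\>{\rangle}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}\def\Tr{\operatorname{Tr}}
\def\step#1{\medskip\noindent{\it Step #1}.}

\begin{document}

\title{A planar domain in which waves can be controlled from every open set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a smooth bounded domain, a wave can follow a periodic billiard trajectory for an arbitrarily long time. Hence there are open sets from which waves cannot be observed or controlled.

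We remove a set of Hausdorff dimension zero from the disc and obtain a connected domain in which the Dirichlet wave equation is observable, exactly controllable and exponentially stabilizable from {\em every} nonempty open set. In this domain, all waves of sufficiently high frequency spread their energy almost uniformly on time average.
\end{abstract}

\maketitle

\section{Introduction}

Is there a membrane whose vibrations can all be brought to rest, in a fixed time, by a force acting on an arbitrary small patch? If the membrane has a smooth edge then the answer is negative. Control from an open set requires that every ray of geometric optics reach that set \cite{Ral, BLR}, and every smooth bounded domain contains a periodic ray \cite{BG}. We show in Theorem \ref{main} that the answer is positive for a domain with a rough boundary. The equation is the ordinary wave equation with the Dirichlet condition, and one domain works for all frequencies and all open sets.

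The domain is a disc with a dust of Cantor sets near its rim. Almost every ray misses the dust and moves as in the circular billiard, which is integrable. Waves behave differently. The dust has positive capacity, and at every high frequency some layer of it acts as a diffusely reflecting wall. The result is a room in which every high-pitched sound becomes diffuse, as is assumed in Sabine's theory of reverberation.

The link between rays and control goes back to Ralston \cite{Ral} and to Rauch and Taylor \cite{RT1}. For smooth domains it was established in \cite{BLR, BuG}, and it has been extended to $C^2$ domains with $C^1$ metrics in \cite{BDL}. Control from arbitrary open sets is known for the Schr\"odinger equation on tori and on hyperbolic surfaces \cite{AM, Jin}, but it fails there for waves.

A related question is quantum unique ergodicity, that is, equidistribution of all high eigenfunctions. It can fail in ergodic billiards \cite{Has}. Chatterjee and Galkowski \cite{CG} achieved it by a small nonlocal perturbation of the Dirichlet Laplacian, and asked whether one could perturb the domain instead. Control of waves is a more demanding matter, because it involves all linear combinations of eigenfunctions with nearby frequencies. We prove that these equidistribute too.

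Our methods come from three areas. Many tiny Dirichlet holes act as a positive potential \cite{RT2, CM}. A weak random potential leads to radiative transfer \cite{Sp, EY}. The latter theorems concern initial data independent of the medium, while we must allow the worst data. For this we use the theorem of Bandeira, Boedihardjo and van Handel \cite{BBH}, which compares a Gaussian matrix with its analogue in free probability. Other random matrix inequalities have been applied to weak random potentials in \cite{BDH}.

Precise statements are in Section \ref{s2}. Section \ref{s3} reduces the problem to a question about quasimodes. Sections \ref{s4}--\ref{s7} build a diffusely reflecting potential, and Section \ref{s8} replaces it with Cantor sets.

\section{The main result, a conjecture and open problems}\label{s2}

Let $\D$ be the open unit disc and let $\|\cdot\|$ be the $L^2$ norm. For an open set $\Omega\subset\D$, let $-\Delta_\Omega$ be the Laplacian with form domain $H^1_0(\Omega)$. A {\it wave} is a solution of $\partial_t^2u=\Delta_\Omega u$ with finite energy $\mathcal E(u)=\frac12(\|\partial_tu\|^2+\|\nabla u\|^2)$. {\it Frequencies} are eigenvalues of $(-\Delta_\Omega)^{1/2}$.

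A {\it test operator} is a classical pseudodifferential operator $A$ of order $0$ whose kernel has compact support in $\D\times\D$. We write $\bar A$ for the mean of its principal symbol over $\D\times S^1$.

\begin{definition}
A {\it quasimode sequence} of a self-adjoint operator $H$ is a sequence of unit vectors $u_n$ such that $\|(H-\la_n^2)u_n\|=o(\la_n)$ for some $\la_n\to\infty$. It {\it equidistributes} if $\<Au_n,u_n\>\to\bar A$ for every test operator $A$.
\end{definition}

\begin{theorem}\label{main}
For every $\eps>0$ there is a set $K\subset\{1-\eps<|x|<1\}$, closed in $\D$ and of Hausdorff dimension zero, such that the connected domain $\Omega=\D\setminus K$ has the following properties.

(i) For every nonempty open set $\omega\subset\Omega$ there are $T,C<\infty$ such that all waves satisfy
\begin{equation}\label{obs}
\mathcal E(u)\le C\int_0^T\!\!\int_\omega|\partial_tu|^2\,dx\,dt .
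\end{equation}

(ii) For every $h\in C(\overline\D)$ and $\kappa>0$ there are $T,\Lambda<\infty$ such that all waves with frequencies above $\Lambda$ satisfy
$$\Big|\frac1T\int_0^T\!\!\int_\Omega h\,|\partial_tu|^2\,dx\,dt-\frac{\mathcal E(u)}{|\Omega|}\int_\Omega h\,dx\Big|\le\kappa\,\mathcal E(u).$$

(iii) Every quasimode sequence of $-\Delta_\Omega$ equidistributes.
\end{theorem}

By duality, \eqref{obs} says that any finite energy state can be steered to any other by a force in $L^2((0,T)\times\omega)$. It also implies that the damping term $\one_\omega\partial_tu$ makes the energy decay at a uniform exponential rate \cite{Har}. Part (iii) applies in particular to eigenfunctions.

The theorem is a combination of three propositions. Let
$$W(x)=\exp\big(|\log|x||^{-1/20}\big).$$

\begin{proposition}\label{p1}
If $\Omega\subset\D$ is open, connected and of full measure, then (iii) implies (i) and (ii).
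\end{proposition}

\begin{proposition}\label{p2}
There is a measurable function $V$ on $\D$ with $W/2\le V\le2W$ such that every quasimode sequence of $-\Delta+V$ equidistributes.
\end{proposition}

\begin{proposition}\label{p3}
Let $W/2\le V\le 2W$ and $\eps>0$. There is a set $K\subset\{1-\eps<|x|<1\}$, closed in $\D$ and of dimension zero, with the following property. For every quasimode sequence $u_n$ of $-\Delta_{\D\setminus K}$ there is a quasimode sequence $u_n'$ of $-\Delta+V$ such that $\|u_n-u_n'\|\to0$.
\end{proposition}

\begin{remark}
Our domain is infinitely connected and is obtained by a random construction. The proof gives no value for $T$.
\end{remark}

\begin{conjecture}
Every bounded domain in $\mathbb R^n$, $n\ge2$, acquires property (i) after the removal of a suitable relatively closed set of dimension $n-2$.
\end{conjecture}

\begin{problem}
Can a simply connected planar domain have property (i)? Can a Lipschitz domain have it?
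\end{problem}

\section{From quasimodes to waves}\label{s3}

\begin{proof}[Proof of Proposition \ref{p1}]
(i) We use the Hautus test \cite[Thm.~5.1]{Mil}. A unitary group $e^{itB}$ is observable in finite time through a bounded operator $O$ if and only if $\|z\|\le C(\|(B-\la)z\|+\|Oz\|)$ for all real $\la$ and all $z$ in the domain of $B$.

Suppose that this fails for the wave group. Then there are unit vectors $z_n=(u_n,v_n)\in H^1_0\times L^2$ with $(B-\la_n)z_n\to0$ and $\one_\omega v_n\to0$. If $\la_n$ has a bounded subsequence, compactness yields an eigenfunction vanishing on $\omega$. This is impossible because $\Omega$ is connected. Otherwise $\|v_n\|^2\to1/2$, and $v_n$ is within $o(1)$ of a function with frequencies $|\la_n|+o(1)$. This contradicts (iii).

(ii) By (iii), $|u_n|^2dx$ converges weakly to the uniform distribution on $\overline\D$ for every quasimode sequence. Let $h_0$ be $h$ minus its mean. It follows that there are $\delta$ and $\Lambda$ such that $|\<h_0v,v\>|\le\kappa\|v\|^2$ whenever the frequencies of $v$ exceed $\Lambda$ and lie in an interval of length $\delta$.

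Choose $\varphi$ with $\widehat\varphi\in C_c^\infty$ and $\|\varphi-\one_{[0,1]}\|\le\kappa$. For large $T$, every value of the Fourier transform in $t$ of $\varphi(t/T)\partial_tu$ is such a function $v$. By Plancherel's theorem, $T^{-1}\int_0^T\<h_0\partial_tu,\partial_tu\>dt=O(\kappa)\mathcal E(u)$. Finally, the mean of $\|\partial_tu\|^2$ over $[0,T]$ is $(1+O(1/T))\mathcal E(u)$.
\end{proof}

\section{A soft wall}\label{s4}

Time will not appear again. From now on $(r,\theta)$ are polar coordinates, $t=\log r$, and derivatives in $t$ are denoted by primes.

Let $\la$ be large and put $\ell=\log\la$, $w=\ell^{-21}$. We write $F\lesssim G$ for $F\le CG$, and $F\prec G$ for $F\le C\ell^CG$. A quantity is {\it negligible} if it is $O(\la^{-c})$ for some $c>0$. We fix constants $0<a\ll b\ll d\ll1$, each small in terms of the next. A constant $C$ in an exponent of $\la$ does not depend on them. Define
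$$\gamma=W^{1/2}(\log W)^{23},\qquad \A_j=\{e^j\le W<e^{j+1}\},\qquad Z=\{\la^{1.9}\le W\le(1-\la^{-a})\la^2\}.$$
The function $\gamma$ will be the intensity of a noise, and $Z$ is the annulus where the noise matters at frequency $\la$. Note that $\gamma\prec\la$ on $Z$.

The operator $P=-\Delta+W$ is essentially self-adjoint on $C_c^\infty(\D)$. Let $\X$ be its form domain with the norm $\|u\|_\X^2=\<(\la+|P-\la^2|)u,u\>$, and let $\X'$ be the dual space. Then
\begin{equation}\label{triv}
\la\|u\|^2+\la^{-1}\<Pu,u\>\lesssim\|u\|_\X^2 .
\end{equation}

On the angular mode $u=\psi(t)e^{im\theta}$ we have $r^2(P-\la^2)u=-(\psi''+q\psi)e^{im\theta}$, where
$$q=U-m^2,\qquad U=r^2(\la^2-W),\qquad U'=r^2(2\la^2-2W-W').$$
We have $W'\asymp W/w$ on $Z$. The function $U$ has a single critical point $t_c$, and $W(t_c)\asymp\la^2w$. Let $Z_0=\{|t-t_c|\le w\}$. For fixed $C$,
\begin{equation}\label{U}
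|U'|\gtrsim r^2(\la^2+W)\ \text{ off } Z_0,\qquad -U''\gtrsim\la^2/w\ \text{ for } t\ge t_c-Cw .
\end{equation}
On $Z_0$ we have $|U''|\asymp\la^2/w$ and $\gamma\asymp\la\ell^2w^{-1/2}$. If $F=-\psi''-q\psi$ and $\chi$ is real, integration by parts gives the multiplier identity
\begin{equation}\label{mult}
\int(\chi U'+2\chi'q+\tfrac12\chi''')|\psi|^2dt=\Re\int F\,(2\chi\bar\psi'-\chi'\bar\psi)\,dt .
\end{equation}

\begin{lemma}\label{wall}
Let $u=\sum_m\psi_m(t)e^{im\theta}$.

(i) $\|u\|\prec\|\one_{Z_0}u\|+\la^{-1}\|(P-\la^2)u\|$.

(ii) If $\la^{-1/4}\le\delta\le1$ and $B_m=\{t\notin Z_0: q\le\delta\la^2\}$, then
$$\sum_m\int_{B_m}(\la+W^{1/2})|\psi_m|^2r^2dt\prec\delta^{1/8}\|u\|_\X^2 .$$

(iii) If $Q\subset\{W\le\la^{21}\}$ is a square of side at least $\la^{-20}$, then $|Q|^{-1}\int_Q|u|^2\prec\|u\|^2_\X$.

(iv) On $\{W\le(1-\la^{-a}/2)\la^2\}$ we have $\|u\|_{L^6}^2\prec\la^{-2/3+Ca}\|u\|_\X^2$.

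(v) Suppose that the modes of $u$ lie in an interval $I$ of at most $3\la$ integers, $|x|\ge1/e$ and $W(x)\le(1-\la^{-a})\la^2$. Then $|u(x)|^2\prec\la^{Ca}(|I|/\la)^{1/3}\|u\|_\X^2$.
\end{lemma}

\begin{proof}
Write $f=(P-\la^2)u$. Let $\vartheta$ decrease smoothly from $1$ to $-1$ across $Z_0$, with $\vartheta(t_c)=0$. Part (i) is trivial on modes $|m|>2\la$. On the other modes it follows from \eqref{U} and \eqref{mult} with $\chi=\vartheta$.

For (ii), consider one mode. Choose a positive smooth function $\varphi_0$ which equals $1$ on $(-\infty,1]$, is a multiple of $z^{-1/4}$ for large $z$, and satisfies $\varphi_0+2z\varphi_0'\ge0$. Put $\varphi=\delta^{-1/4}\varphi_0(q/\delta\la^2)$ and $\chi=\vartheta\varphi$. Then
$$\chi U'+2\chi'q\ge\delta^{-1/4}|U'|\one_{B_m}-C\la^2w^{-1}\one_{Z_0},\qquad |\chi'''|\prec\delta^{-4}r^2 .$$
Since $\varphi^2q\lesssim\la^2$, multiplying the equation by $r^2\varphi^2\bar\psi$ gives $\int r^2\varphi^2|\psi'|^2\prec\la^2\|u\|^2+\|f\|^2$. So \eqref{mult} yields $(\la^2+W)\one_{B_m}\prec\delta^{1/4}(\la+|P-\la^2|)^2$ on this mode. Now use the operator monotonicity of the square root.

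The other parts rest on the following remark. Suppose that a seminorm $p$ satisfies
\begin{equation}\label{int}
p(u)^2\le\Lambda\|u\|^2+\Lambda^{-1}\|f\|^2\ \ (\la\le\Lambda\le\la^2),\qquad p(u)^2\le\<(P+\la^2)u,u\>.
\end{equation}
Then $p(u)^2\lesssim\ell\|u\|_\X^2$, by a dyadic decomposition with respect to $\la+|P-\la^2|$.

We also need the semiclassical form of Sogge's estimates \cite[Thm.~1]{KTZ}; see also \cite{SZ}. Let $V_0$ be real and lie in a bounded subset of $C^\infty$ of the unit disc. Let $h\le1$ and $n=\|v\|+h^{-1}\|(-h^2\Delta+V_0)v\|$. On the disc of radius $1/2$ we have $\|v\|_\infty^2\lesssim h^{-1}\log(2/h)n^2$, and if $V_0\le-1/2$ then $\|v\|_{L^6}\lesssim h^{-1/6}n$. (The frequency localization assumed in \cite{KTZ} is removed by elliptic regularity.)

(iii) Rescale discs of radius $\min(\la/\Lambda,\ell^{-22})$ to unit size. The first estimate gives $|u|^2\prec\Lambda\|u\|^2+\Lambda^{-1}\|f\|^2$ on $\{W\le3\la^2\}$. If $\chi$ is a cutoff to $\{W\ge2\la^2\}$, then $\|\chi u\|_{H^1}^2\prec\|u\|^2+\|f\|\|u\|$. Moreover $|Q|^{-1}\int_Q|v|^2\lesssim\ell\|v\|^2_{H^1}$ for all $v$. So \eqref{int} holds up to powers of $\ell$.

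(iv) Use the second estimate on discs of radius $\min(\la/\Lambda,\la^{-2a})$ and add over the discs. If $h>1$ then $h\le\la^{Ca}$ and elliptic regularity suffices. The second condition in \eqref{int} follows from the Gagliardo--Nirenberg inequality.

(v) Let $B$ be the disc with center $x$ and radius $1/\la$. Elliptic regularity gives $|u(x)|\lesssim\la^{1/3}\|u\|_{L^6(B)}+\la^{-1}\|f\|_{L^2(B)}$. By Bernstein's inequality in $\theta$, an $L^p$ norm on $B$ is at most $C(|I|/\la)^{1/p}$ times the norm on the annulus swept out by $B$. Together with the proof of (iv), this gives the first condition in \eqref{int}. The second follows from $|u(x)|^2\lesssim|I|\,\|u\|\,\|u\|_{H^1}$.
\end{proof}

\section{An absorbing wall}\label{s5}

On average, the noise will act as a complex potential. This section studies the corresponding Green function.

Let $s(x)=e^{-3j/5}$ on $\A_j$. A {\it cell} is a square of the grid of mesh $e^{-3j/5}$ contained in $\A_j$. On $Z$ we have $s\lesssim\la^{-1.14}$. Write $\delta_Q=\one_Q/|Q|$, and let $R_0=(-\Delta+\la^2)^{-1}$ in the plane. There is a constant $c_0$ such that $\<R_0\delta_Q,\delta_Q\>=c_0-\frac1{2\pi}\log(s\la)+O(s\la)$ for squares of side $s$. Put
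$$\mu=\frac i4+c_0-\frac1{4\pi}\log\big(s^2(\la^2-W)\big),\qquad\Sigma=\gamma\mu\one_Z+W\one_{\{W<\la^{1/2}\}},$$
and $M=(P-\la^2-\Sigma)^{-1}$. The kernel of $M$ is symmetric, and
\begin{equation}\label{ward}
\Im M=\tfrac14M\gamma\one_ZM^*=\tfrac14M^*\gamma\one_ZM .
\end{equation}

\begin{lemma}\label{crude}
The operator $M$ exists and $\|M\|_{\X'\to\X}\prec1$. The kernel $G$ of $M-R_0$ is continuous. If $x\in Z$ lies in a square $Q$ of side $s(x)$, then $\la^{1/2}\|M(\delta_x-\delta_Q)\|$ and $\<G\delta_Q,\delta_Q\>-G(x,x)$ are negligible.
\end{lemma}

\begin{proof}
If $(P-\la^2-\Sigma)u=f$ then $\int_Z\gamma|u|^2\le4\|f\|\|u\|$. Lemma \ref{wall} (i) gives $\|u\|\prec\|f\|/\la$, so $M$ exists by the Fredholm alternative. The first bound follows from
$$M=R+R(\Sigma-i\la)R+R(\Sigma-i\la)M(\Sigma-i\la)R,\qquad R=(P-\la^2-i\la)^{-1}.$$
For a square $B$ of side $1/\la$ centered at $x$, Lemma \ref{wall} (iii) now gives $\|\one_BM\|\prec\la^{-3/2}$ and $\|\one_BM\one_B\|\prec\la^{-2}$. Rescale $B$ to unit size and apply interior regularity in each variable. We find that $\la^{1/2}M\delta_x\in L^2$ and $G(x,y)$ have $C^{1/2}$ norms $\prec1$ in the rescaled variables. Finally, $s\la$ is negligible.
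\end{proof}

For $x\in Z$ let $\tau(x)=4\la\|M\delta_x\|^2$. It measures the mean lifetime of a ray emitted at $x$.

\begin{lemma}\label{green}
(i) $\|M\|_{L^2\to L^2}\lesssim1/\la$.

(ii) For $x$ and $Q$ as in Lemma \ref{crude}, $\<M\delta_Q,\delta_Q\>-\mu(x)$ and $\Im M(x,x)-1/4$ are negligible.

(iii) $\Tr\Im M\to\pi/4$, and $\Tr(A\Im M)\to\pi\bar A/4$ for test operators $A$.

(iv) For a test operator $A$, we have $\la|\<AM^*\delta_x,M\delta_x\>|\le o(1)\tau(x)+O(\la^{-c})$ uniformly in $x\in Z$.
\end{lemma}

\begin{proof}
\step1 We start with the WKB approximation. Let $\psi^-$ and $\psi^+$ solve $\psi''+(q+r^2\Sigma)\psi=0$, with $\psi^-$ bounded as $t\to-\infty$ and $\psi^+$ decaying as $t\to0$. We allow real values of $m$. We have $M(x,y)=\frac1{2\pi}\sum_mM_m(t_x,t_y)e^{im(\theta_x-\theta_y)}$, where $M_m$ is the Green function built from $\psi^\pm$.

Let $k=\sqrt q$ and $\Gamma=r^2\Im\Sigma$, and let $I_m$ be the interval $\{q\ge\la^{2-2d}\}$. On $I_m$ write a solution as $\psi=k^{-1/2}(\alpha+\beta)$, $\psi'=ik^{1/2}(\alpha-\beta)$. Then
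$$\alpha'=i\tilde k\alpha+c_+\beta,\quad\beta'=-i\tilde k\beta+c_-\alpha,\qquad\tilde k=k+\frac{r^2\Sigma}{2k},\quad c_\pm=\frac{k'\pm ir^2\Sigma}{2k}.$$
The flux $\Im(\bar\psi\psi')=|\alpha|^2-|\beta|^2$ has derivative $-\Gamma|\psi|^2$. Hence the reflection coefficients $\rho^+=\beta^+/\alpha^+$ and $\rho^-=\alpha^-/\beta^-$ have modulus at most $1$.

The function $\rho=\rho^+$ satisfies $\rho'=-2i\tilde k\rho+c_--c_+\rho^2$. The supremum and the variation of $c_\pm/k$ are $O(\la^{-1+Cd})$. So $\rho-(c_-+c_+\rho^2)/(2ik)$ solves the same equation without the terms $c_\pm$, up to an error of total mass $O(\la^{-1+Cd})$. An integration by parts shows that $\int c_+\rho\,dt$ is equally small. The same holds for $\rho^-$. Therefore, for $t_1\le t_2$ in $I_m$ and $e=\exp(i\int_{t_1}^{t_2}\tilde k)$,
\begin{equation}\label{wkb}
\begin{aligned}
\rho^+(t_1)&=e^2\rho^+(t_2)+O(\la^{-1/2}),&\quad\alpha^+(t_2)&=e\,\alpha^+(t_1)(1+O(\la^{-1/2})),\\
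\rho^-(t_2)&=e^2\rho^-(t_1)+O(\la^{-1/2}),&\beta^-(t_1)&=e\,\beta^-(t_2)(1+O(\la^{-1/2})).
\end{aligned}
\end{equation}
Here $|e|^2=\exp(-\int_{t_1}^{t_2}\Gamma/k)$.

Suppose that $k_*=k(t_c)\ge\la^{1-b}$. We claim that $\int_{I_m}\Gamma/k\gtrsim\ell^2$. If $k_*\ge C\la w^{1/2}$, use the interval $\{k_*^2/8\le W\le k_*^2/4\}$. Otherwise use $\{|t-t_c|\le ck_*w^{1/2}/\la\}$. It follows that $\rho^-\rho^+=O(\la^{-1/2})$ on $I_m$. The Wronskian is $-2i\alpha^+\beta^-(1-\rho^-\rho^+)$, so
\begin{equation}\label{Mm}
M_m(t_1,t_2)=\frac{i\,e\,(1+\rho^-(t_1))(1+\rho^+(t_2))}{2\sqrt{k(t_1)k(t_2)}}\,\big(1+O(\la^{-1/2})\big).
\end{equation}
In the same way, $\rho^+(t)=O(\la^{-1/2})$ if $m^2+W(t)\le(1-\eps)\la^2$, $t\in I_m$, and $\eps>0$ is fixed.

\step2 We prove (i). Let $Y$ be the disc $\{\gamma<\la\ell^{10}\}$. It is disjoint from $Z_0$, and $U'\ge\la^2r^2$ on it. Hence
\begin{equation}\label{time}
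\int_{Y\cap I_m}r^2k^{-1}dt\lesssim1/\la .
\end{equation}
If $I_m$ meets $Y$ then $k_*^2\gtrsim\la^2w$, so \eqref{Mm} applies. The kernel $M_m$, restricted to $Y\cap I_m$ in both variables, therefore has Hilbert--Schmidt norm $O(1/\la)$ on $L^2(r^2dt)$. The sets $Y\setminus I_m$ and $\{W>(1-\la^{-a})\la^2\}$ contribute $o(1/\la)$ to $\|M\|$, by Lemmas \ref{wall} (ii) and \ref{crude}. By \eqref{ward}, $\|\one_{Z\setminus Y}M\|^2\lesssim\|M\|/\la$, and likewise for $M^*$. This proves (i).

\step3 We next find how $\rho^\pm$ depends on $m$. Fix $t\ge-1$ with $W(t)\le(1-\la^{-a})\la^2$. Call $m$ {\it regular} if $|m|\ge\la^{1-b}$ and $q(t)\ge\la^{2-2b}$. Let $\Theta_m^-$ and $\Theta_m^+$ be the integrals of $2m/k$ over the parts of $I_m$ to the left and to the right of $t$. We claim that for regular $m$,
\begin{equation}\label{phase}
\rho^\pm_{m+1}(t)=e^{-i\Theta_m^\pm}\rho_m^\pm(t)+O(\la^{-d/2}).
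\end{equation}

We treat $\psi=\psi^-$; the other case is the same. Differentiating the equation in $m$ gives $\psi^2\partial_m(\psi'/\psi)=2m\int_{-\infty}^t\psi^2$. Equivalently,
$$\partial_m\rho^-=-im\,\beta(t)^{-2}\int_{-\infty}^t\psi^2+O(\la^{-1/2}).$$
Let $t_e$ be the left end of $I_m$. Integrate the derivatives of $|\psi'|^2+q|\psi|^2$ and $\Re(\bar\psi\psi')$ over $(-\infty,t_e)$. With all integrals taken over this half-line, we get
\begin{gather*}
\int|U'||\psi|^2\prec\la^{1-d}|\beta(t_e)|^2+\la\int|\psi\psi'|,\\
\int\big(|\psi'|^2+\max(-q,0)|\psi|^2\big)\lesssim|\beta(t_e)|^2+\la^{2-2d}\int|\psi|^2 .
\end{gather*}
Regularity of $m$ and \eqref{U} give $|U'|+\max(-q,0)\gtrsim\la^{2-3b}$ there. Hence $\int|\psi|^2\prec\la^{-1-d+3b}|\beta(t)|^2$.

On $(t_e,t)$ we have $\psi^2=(\alpha^2+\beta^2+2\alpha\beta)/k$. The first two terms oscillate, and integration by parts bounds their integrals by $\la^{-2+Cd}|\beta(t)|^2$. By \eqref{wkb}, $\alpha\beta=\beta(t)^2(\rho^-(t)+O(\la^{-1/2}))$. Thus $\partial_m\rho^-=-i\Theta^-\rho^-+O(\la^{-d/2})$. Since $\partial_m\Theta^\pm=O(\la^{-1+Cd})$, we obtain \eqref{phase}.

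We have $\la^{-4b}\le|\Theta^\pm_m|\le4$. The lower bound holds because $|U'|\prec\la^2$ on $I_m$. For the upper bound, note that $U'\ge1.9U$ for $t\le t_c-Cw$, so this range contributes at most $2\pi/1.9$. The rest contributes $O(w^{1/2})$ by \eqref{U}. Solving \eqref{phase} for $\rho_m^\pm$ in terms of $\rho_{m+1}^\pm-\rho_m^\pm$ and summing by parts, we see that
\begin{equation}\label{cancel}
\sum_{m\in I}\rho^\pm_m(t)/k(t)\quad\text{and}\quad\sum_{m\in I}\rho_m^\pm(t)/\la\quad\text{are negligible}
\end{equation}
for every interval $I$ of regular modes.

\step4 We deal with the other modes and prove (ii). The modes with $|m|<\la^{1-b}$ or $|q(t)|<\la^{2-2b}$ fill at most three intervals of length $O(\la^{1-b})$. By Lemma \ref{wall} (v), the corresponding part of $\delta_x$ is negligible in $\X'$.

If $q(t)\le-\la^{2-2b}$, let $\psi_0$ be the function $e^{-|k||\cdot-t|}/(2|k|)$, with $k=k(t)$, cut off smoothly at distance $|k|^{-1/2}$. It solves the equation for $M_m(\cdot,t)$ up to an error of norm $\prec\la^{1+b}|k|^{-3/2}$. Therefore
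$$\|M_m(\cdot,t)\|^2\prec\la^{2b}|k|^{-3},\qquad|M_m(t,t)-1/(2|k|)|\prec\la^{1+2b}|k|^{-3}.$$
The sum of $|k|^{-3}$ over these modes is $O(\la^{-2+3b})$. We record a consequence for later use:
\begin{equation}\label{irr}
\begin{gathered}
\text{the irregular part of $\la^{1/2}M\delta_x$ is negligible in $L^2$,}\\
\text{and the regular part of $M\delta_x$ has $\X$ norm $\prec\la^{Ca}$.}
\end{gathered}
\end{equation}

The diagonal of $R_0$ on mode $m$ is $(1+O(1/(\la+|m|)))/(2\sqrt{\la^2r^2+m^2})$. Combining this with \eqref{Mm} and \eqref{cancel}, we get, up to negligible errors,
\begin{equation}\label{diag}
G(x,x)=\frac1{4\pi}\int_{\mathbb R}\Big(\frac i{\sqrt{U-m^2}}-\frac1{\sqrt{\la^2r^2+m^2}}\Big)dm=\frac i4+\frac1{4\pi}\log\frac{\la^2}{\la^2-W}.
\end{equation}
Now (ii) follows from Lemma \ref{crude}.

\step5 It remains to prove (iii) and (iv). Let $W(t_0)=\la^{1/2}$. For $t_1\le t_0\le t$ we may take $\psi^-=J_m(\la r)$, and then $M_m(t_1,t)=a_m(t)J_m(\la e^{t_1})$. Suppose that $A$ is supported in $\{r\le1-2\eps\}$. For $|m|>(1-\eps)\la$, the function $J_m(\la r)$ is exponentially smaller on this disc than on $\{t\le t_0\}$, so these modes can be ignored. For the others, Debye's formula \cite{Olv} gives
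$$\beta^-(t_0)=(2\pi)^{-1/2}e^{-i\phi_m}(1+o(1)),\qquad\phi_{m+1}-\phi_m=-\arccos(m/\la)+o(1).$$

By \eqref{ward}, $\Im M$ acts on mode $m$ in $\{t\le t_0\}$ as $J_m\otimes J_m$ times $\int\Gamma|a_m|^2dt$. This integral is the flux of $\psi^+$ at $t_0$ divided by the squared modulus of the Wronskian, which is $\pi/2+o(1)$. So on compact subsets of $\D$, the operator $\Im M$ is within $o(1)$ in trace norm of the kernel $\frac14J_0(\la|x-y|)$. The latter is an average of projections on plane waves, and $\Tr(A\Im M)\to\pi\bar A/4$ follows. To compute $\Tr\Im M$, use \eqref{diag} as well. The region $\{W>(1-\la^{-a})\la^2\}$ contributes negligibly, by \eqref{ward} and Lemmas \ref{wall} (ii) and \ref{crude}.

If $W(x)\ge\la^2/\ell$ then $\la^{1/2}M\delta_x$ is negligible on the support of $A$, by \eqref{Mm} and \eqref{irr}. So in (iv) assume that $W(x)<\la^2/\ell$, and measure angles from $x$. By Step 1, $a_{m+1}/a_m=e^{-i\arccos(m/\la)}+o(1)$. Up to a negligible error, $M\delta_x$ is given on the support of $A$ by
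$$\frac1{4\pi^2}\int e^{i\la y\cdot(\cos\varphi,\sin\varphi)}h(\varphi)\,d\varphi,\qquad h(\varphi)=\sum_{|m|\le(1-\eps)\la}(-i)^ma_me^{im\varphi},$$
and $\|h\|^2\lesssim\tau(x)$. Up to $o(\|h\|)$, multiplying $h$ by a smooth function $\chi$ multiplies its $m$-th coefficient by $\chi(\pi/2+\arccos(m/\la))$. So $h$ is concentrated on a closed arc in $\{\cos\varphi<0\}$. The function $M^*\delta_x$ is the complex conjugate of $M\delta_x$, so its plane waves come from the opposite arc. The map from $h$ to the superposition has norm $O(\la^{-1/2})$ into $L^2(\D)$, and $A$ does not connect disjoint cones of frequencies. This proves (iv).
\end{proof}

\section{A random walk in the wall}\label{s6}

A ray absorbed at a point of $Z$ will be emitted again from that point. The successive points form a Markov chain. Let
$$Tg(x)=\int_Z|M(x,y)|^2g(y)\gamma(y)\,dy,\qquad d\varpi=\la^{-1}\gamma\one_Z\,dx .$$
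The operator $T$ is symmetric with respect to $\varpi$, and $\varpi(Z)\asymp\ell^2$. By \eqref{ward} and Lemma \ref{green} (ii), $T1-1$ is negligible.

Let $S$ be an annulus $\A_j$ with $e^j\asymp\la^2\ell^{-4}$. Then $\varpi(S)\asymp1$, and the part of $Z$ enclosed by $S$ also has mass $O(1)$. We think of $S$ as the visible surface of the wall.

Call a function {\it slow} if its oscillation on each cell in $Z$ is negligible. By Lemma \ref{crude}, $Tg$ is slow for bounded $g$. So is $F_A(x)=4\la\<AM\delta_x,M\delta_x\>$ for a bounded operator $A$. We say that $A$ has {\it finitely many harmonics} if its conjugate by a rotation is a trigonometric polynomial in the angle of rotation.

\begin{lemma}\label{walk}
(i) There is a slow function $g$ with $|g|\lesssim\ell^4$ and $Tg-g\ge c-C\ell^2\tau$, where $c>0$.

(ii) $\one_S\lesssim\tau\lesssim T\one_S+\ell^{-10}$.

(iii) Let $A$ be a fixed bounded self-adjoint operator with finitely many harmonics. There are a slow function $g$ and a number $c_A$, both $O(1)$, such that
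$$g-Tg=F_A-c_A\one_S+O(\ell^{-10}).$$
The same holds with $M^*$ in place of $M$ in the definition of $F_A$.
\end{lemma}

\begin{proof}
\step1 Part (i) is a version of the $K$-integral of radiative transfer \cite{Ch}. Let $f$ be smooth and nondecreasing, equal to $\sqrt z$ on $[\la^{-0.1},1]$, and constant for $z\le\la^{-0.1}/2$ and for $z\ge2$. Put $\chi=\ell^2\la^{-1}(f(W/\la^2)-C_1)$. Then $\chi'\asymp\gamma/\la^2$ on $Z$. We have $U'=2U-r^2W'$ and $\chi'W\lesssim\ell^2W'/\la$, so for large $C_1$,
$$\chi U'+2\chi'q\ge2\chi'(\la^2r^2-m^2)-C\ell^2\la r^2 .$$
Define $g$ by $g'=\chi\Gamma$, $g(-\infty)=0$. It is slow and $|g|\lesssim\ell^4$.

Fix $x\in Z$ and let $t=\log|x|$. Apply \eqref{mult} to $\psi=M_m(\cdot,t)$, for which $F=\delta_t+r^2\Sigma\psi$, and sum over regular $m$. We have $\int\Gamma|\psi|^2=\Im M_m(t,t)$. By \eqref{Mm} and \eqref{cancel}, the sum of these numbers over regular $|m|\le\la/2$ is bounded below. Their total sum is bounded, and $r=1-o(1)$ on $Z$. Off $Z$, the term with $\chi'$ is negligible, by Lemma \ref{wall} (ii) on the outer side and because $\chi'\prec\la^{-1.05}$ on the inner side. So the left side of \eqref{mult} sums to at least $c-C\ell^2\tau(x)$.

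On the right side, $\delta_t$ contributes the real part of
$$\chi(\psi'(t+)+\psi'(t-))-\chi'\psi(t)=\chi\,\frac{\rho^+-\rho^-}{1-\rho^-\rho^+}-\chi'\psi(t).$$
Its sum is negligible by \eqref{cancel}. The function $\chi r^2\one_Z\Re\Sigma$ has variation $\prec1$, and $\sum_m|\psi|^2$ is negligible on $Z$ by Lemma \ref{wall} (v) with $|I|=1$ and \eqref{irr}. So $\one_Z\Re\Sigma$ contributes negligibly, after an integration by parts. The part of $\Sigma$ off $Z$ is at most $\la^{1/2}$ and is negligible by the Cauchy--Schwarz inequality. Finally, $\Im\Sigma$ contributes
$$2\int g'\,\Im(\bar\psi\psi')=2\int(g-g(t))\,\Gamma|\psi|^2 ,$$
which sums to $\pi(Tg-g)(x)$ up to a negligible error. This proves (i).

\step2 For $x\in Z$ with $W(x)\le\la^2/2$ and $t=\log|x|$, let
$$p(x)=\frac1\la\sum_{\la^{1-b}\le m\le\la/2}\exp\Big(-\int_{-\infty}^t\Gamma/k\Big).$$
Let $p(x)=0$ for other $x$. Note that $p\asymp1$ on $S$.

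The set $Z\setminus Y$ contributes $O(\ell^{-10})$ to $\tau$ by \eqref{ward}. The region beyond $Z$, the irregular modes and the sets $Y\setminus I_m$ contribute negligibly, by Lemma \ref{wall} (ii) and \eqref{irr}. On $Y\cap I_m$ we use \eqref{Mm} and \eqref{time}. The attenuation factor $|e|^2$ decreases with $|m|$, and it is negligible if $W(x)>\la^2/2$. Hence $\tau\lesssim p+\ell^{-10}$.

For the modes in the definition of $p$, $\rho^+$ is negligible on $Z\cap\{W\le\la^2/2\}$, and $\Theta_m^-=2\arccos(m/\la)+o(1)$ there. By \eqref{phase}, $|1+\rho_m^-|^2+|1+\rho_{m+1}^-|^2\gtrsim1$. So \eqref{Mm} gives
\begin{equation}\label{minor}
\la\sum_m|M_m(t,t_1)|^2\gtrsim p(x)\qquad\text{for } t_1\in S.
\end{equation}
Thus $p\lesssim T\one_S$. Integrating the squared modulus of \eqref{Mm} over $\{3/4\le r\le7/8\}$ shows that $\tau\gtrsim1$ on $S$. This proves (ii).

\step3 On functions of the form $g(t)e^{in\theta}$, the operator $T$ acts by a radial kernel $T_n$. Its density with respect to the radial part of $\varpi$ is a constant multiple of $\la\sum_mM_{m+n}\overline{M_m}$. Fix $n\ne0$. We claim that on $S\times S$,
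\begin{equation}\label{deph}
\sum_m|M_m|^2-\Big|\sum_mM_{m+n}\overline{M_m}\Big|=\min_{|z|=1}\frac12\sum_m|M_m-zM_{m+n}|^2\gtrsim\frac1\la .
\end{equation}
Indeed, for $\la/4\le m\le\la/2$, \eqref{Mm} and \eqref{phase} give
$$\la|M_m-zM_{m+n}|\gtrsim\big|1-z+\rho_m^-(1-ze^{-in\Theta^-_m})\big|-o(1).$$
Here $|\rho^-_m|\asymp1$, because $|\rho^-_m|=1$ at the inner edge of $Z$. Since $\rho_m^-$ turns by the angle $\Theta_m^-$ from one mode to the next, two consecutive terms add up to at least $c|1-ze^{-in\Theta_m^-}|-o(1)$. This is bounded below for a fixed proportion of the modes, which proves \eqref{deph}.

We now use Nummelin's splitting \cite{Num}. Choose a negligible $\eta_0>0$ so that $\hat T=(1-\eta_0)T$ satisfies $\hat T1\le1-\eta_0/2$. For $n\ne0$ let $R=\hat T_n$. For $n=0$ let $Rg=\hat T_0g-c\one_S\int_Sg\,d\varpi$, with $c$ small. Let $|R|$ be the modulus of the kernel. By \eqref{minor} and \eqref{deph},
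$$|R|\le\hat T_0,\qquad1-|R|1\ge c'\one_S+\eta_0/2 .$$
We have $\sum_{j\ge0}|R|^j(1-|R|1)\le1$ and $\hat T\one_S\le|R|\one_S+(1-|R|1)$. Therefore $\sum_j|R|^jT\one_S\lesssim1$.

The function $F_A$ is a finite sum of terms $F_n(t)e^{in\theta}$ with $|F_n|\le\|A\|\tau$. By (ii), truncating $|F_n|$ at the level $CT\one_S$ changes $F_n$ by $O(\ell^{-10})$. Apply $\sum_jR^j$ to the truncated function, multiply by $e^{in\theta}$, add over $n$ and take the real part. The resulting function $g$ is bounded and satisfies the equation in (iii). It is slow because it is the sum of $\hat Tg$, a multiple of $\one_S$ and the truncated $F_A$.
\end{proof}

\section{A random wall}\label{s7}

\begin{proof}[Proof of Proposition \ref{p2}]
Let $\xi_Q$ be independent standard Gaussian variables, indexed by the cells in $\bigcup_{j\ge j_*}\A_j$. A subscript $Q$ on a function denotes its value at the center of $Q$. Put
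$$V=W+\sum_Q\xi_Q\,\gamma_Q^{1/2}s_Q^{-1}\one_Q,\qquad H=-\Delta+V .$$
For large $j_*$, the event $|V-W|\le\min(W^{0.9},W/2)$ has positive probability. We will show that almost every $V$ in this event works.

Fix $\kappa\in(0,1)$ and a self-adjoint test operator $A$ with finitely many harmonics and $\|A-\bar A\|\le1$. We will find $C_*$ such that, apart from an event of probability $O(\la^{-10})$,
\begin{equation}\label{goal}
\<(A-\bar A)u,u\>\le\kappa\|u\|^2+C_*\la^{-2}\|(H-\la^2)u\|^2\qquad\text{for all }u .
\end{equation}
This suffices. Indeed, in a quasimode sequence we may round $\la_n^2$ to an integer, and then the Borel--Cantelli lemma applies. Countably many $\kappa$ and $A$ are enough, since quasimodes tend weakly to $0$, and Fej\'er means over rotations approximate any test operator in norm.

\step1 We simplify the noise. Norms in this step are those of operators from $\X$ to $\X'$. Let $J=P-\la^2-W\one_{\{W<\la^{1/2}\}}$ and $N_Q=\gamma_Q^{1/2}s_Q\,\delta_Q\delta_Q^*$. We claim that, with the required probability,
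\begin{equation}\label{red}
H-\la^2-\Big(J+\sum_{Q\subset Z}\xi_QN_Q\Big)\quad\text{is negligible.}
\end{equation}

Cells with $W>\la^{20}$ are covered by $W^{0.9}\le\la^{-2}W$ and \eqref{triv}. For the others we use the noncommutative Khintchine inequality $\mathbb E\Tr(\sum\xi_iB_i)^{2p}\le(Cp)^p\Tr(\sum B_i^2)^p$ for self-adjoint $B_i$ \cite[Sect.~9.8]{Pis}. Take $p\approx\ell$. Since $\Tr\sum B_i^2\le\la^C$ in our case, it is enough to check that $\|\sum B_i^2\|$ is negligible.

By Lemma \ref{wall} (iii), $\|\one_Qv\|_{\X'}\prec s_Q\|\one_Qv\|$. So we must bound, for $\|u\|_\X=1$, the integral of $\gamma|u|^2$ over cells not contained in $Z$, and the integral of $\gamma|u-\<u,\delta_Q\>|^2$ over cells contained in $Z$. On the inner side of $Z$ we have $\gamma\prec\la^{0.95}$. On the outer side we use Lemma \ref{wall} (ii). In $Z$, Poincar\'e's inequality gives a bound $\prec\la s^2\|\nabla u\|^2\lesssim(s\la)^2$. This proves \eqref{red}.

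From now on $Q$ ranges over cells in $Z$. Let $(e_Q)$ be an orthonormal basis of an auxiliary space, on which functions of $Q$ act diagonally. Put $Ee_Q=\frac12\gamma_Q^{1/2}s_Q\delta_Q$. Then $4E\mu E^*-\gamma\mu\one_Z$ is negligible. This follows from Poincar\'e's inequality on the cells. The uncovered part of $Z$ lies in $O(\ell)$ annuli of width $O(\la^{-1.14})$, where we use the trace inequality on circles.

So $(J-4E\mu E^*)^{-1}$ differs negligibly from $M$ as an operator from $\X'$ to $\X$. We call this operator $M$ in what follows; it satisfies $\Im M=MEE^*M^*$. We redefine $\tau$ and $F_A$ with $\delta_Q$ in place of $\delta_x$, and let $T$ be the matrix $T_{QQ'}=|\<M\delta_Q,\delta_{Q'}\>|^2\gamma_{Q'}s_{Q'}^2$. By Lemma \ref{crude}, the conclusions of Lemmas \ref{green} and \ref{walk} hold at the centers of cells with negligible errors. This is the reason for requiring slow functions.

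\step2 We prove a version of \eqref{goal} for free semicircular variables. These are $l_Q+l_Q^*$, where $l_Q$ are the creation operators on the full Fock space. We only use the relations $l_Q^*l_Q=1$ and $l_Q^*l_{Q'}=0$ for $Q\ne Q'$, as in \cite{Leh}. All spaces in this step are tensored with the Fock space. Let $\Phi=2\sum_Q\delta_Qe_Q^*\otimes l_Q$. For any operator $B$ on the first factor, $\Phi^*B\Phi$ is diagonal, with entries $4\<B\delta_Q,\delta_Q\>$. The free model is
$$\mathbf H=J+\sum_QN_Q\otimes(l_Q+l_Q^*)=J+\Phi E^*+E\Phi^* .$$

Let $\eta=\la^{-c}$, with $c>0$ so small that all negligible quantities in this proof are $O(\eta^{10})$. Define a Hilbert norm on $\X'$ by
$$\|F\|_\Y^2=\inf\{\la^{-1}\|f\|^2+\eta^{-2}\|f_1\|_{\X'}^2:F=f+f_1\}.$$
Let $B=\la(\kappa-A+\bar A)$. We claim that for some $C_*$, all large $\la$ and all $u$,
\begin{equation}\label{free}
\eta\|u\|_\X^2\le\<Bu,u\>+C_*\|\mathbf Hu\|_\Y^2 .
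\end{equation}
If not, then along a sequence $\la\to\infty$ there are vectors $u$ such that
$$\la\|u\|^2+\eta\|u\|_\X^2=1,\qquad\<Bu,u\><\eta\|u\|_\X^2,$$
and $\mathbf Hu=F=f+f_1$ with $\|f\|=o(\la^{1/2})$ and $\|f_1\|_{\X'}=o(\eta)$. We write $\approx$ for equality up to $O(\eta^{1/3})$ for numbers, and up to $O(\eta^{9/10})$ for vectors. Such errors absorb $f_1$ and all negligible terms.

\smallskip
{\it (a) Incoming and outgoing waves.} Put
$$y=(\Phi^*+4\mu E^*)u,\quad\tilde y=(\Phi^*+4\bar\mu E^*)u,\qquad v=-M^*\Phi y,\quad\tilde v=-M\Phi\tilde y .$$
Then $y-\tilde y=2iE^*u$, and the equation reads $u=M(F-\Phi E^*u-Ey)$. Let $\mathsf U=E^*M^*\Phi$. For diagonal $g$ we have $\mathsf U^*g\mathsf U=Tg$, so $\mathsf U$ is an isometry up to a negligible error. Apply $\Phi^*$ to the equation. By Lemma \ref{green} (ii), $\Phi^*M\Phi-4\mu$ is negligible, and hence
\begin{equation}\label{src}
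y+\mathsf U^*y\approx\Phi^*Mf .
\end{equation}
Let $z=y+\mathsf Uy$. Using $M-M^*=2iMEE^*M^*$, we can rewrite the equation as
\begin{equation}\label{dec}
u=\frac{v-\tilde v}{2i}+MF-MEz .
\end{equation}

Write $\nu(g)=\<gy,y\>$ and $n=1+\la\|v\|^2+\la\|\tilde v\|^2$. Note that $\nu(\tau)=\la\|v\|^2$. By \eqref{src},
$$\|z\|^2\approx2\Re\<y+\mathsf U^*y,y\>\approx-2\Re\<f,v\>=o(n).$$
We have $\|ME\|^2=\|\Im M\|\lesssim1/\la$ by Lemma \ref{green} (i). So the last two terms in \eqref{dec} have squared $L^2$ norms $o(n/\la)$. Everything that we prove about $y$ and $v$ also holds for $\tilde y$ and $\tilde v$, with $M$ and $M^*$ exchanged.

\smallskip
{\it (b) The measure $\nu$ is almost stationary.} For real $g$, let $C_g=g\mathsf U-\mathsf Ug$. Substituting $\mathsf Uy=z-y$ gives
\begin{align*}
\nu(Tg-g)&=\<gz,z\>-2\Re\<z,gy\>\\
&=2\Re\<z,C_gy\>-\<gz,z\>+2\Re\<\mathsf U^*z,gy\>.
\end{align*}
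By \eqref{src}, $\<\mathsf U^*z,gy\>\approx\<f,M^*\Phi gy\>$, and $\|M^*\Phi gy\|\le\|g\|_\infty\|v\|$. Thus
\begin{equation}\label{stat}
|\nu(Tg-g)|\le o(n^{1/2})\|C_gy\|+o(n)\|g\|_\infty .
\end{equation}
First take $g$ from Lemma \ref{walk} (i). Since $\|C_gy\|\lesssim\ell^4\nu(1)^{1/2}$, we obtain $\nu(1)\lesssim\ell^8n$.

Next take $g$ from Lemma \ref{walk} (iii), for $M^*$ and the operator $A-\bar A$. Then $\nu(|Tg-g|)\lesssim n$. The operator $C_g^*C_g$ is diagonal, with entries $\sum_{Q'}T_{QQ'}(g_{Q'}-g_Q)^2$. Therefore $\|C_{g^2}y\|\lesssim\|C_gy\|$ and
$$\|C_gy\|^2\approx\nu(Tg^2-g^2)-2\nu(g(Tg-g)).$$
Applying \eqref{stat} to $g^2$, we get $\|C_gy\|^2\lesssim n$. So $\nu(Tg-g)=o(n)$, that is,
$$\la\<(A-\bar A)v,v\>=c_{A-\bar A}\,\nu(\one_S)+o(n).$$
To find the constant, integrate the equation in Lemma \ref{walk} (iii) against $\varpi$. By \eqref{ward} and Lemma \ref{green} (iii),
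$$c_{A-\bar A}\,\varpi(S)=16\Tr((A-\bar A)\Im M)+o(1)=o(1).$$
Since $\nu(\one_S)\lesssim\nu(\tau)\le n$, we conclude that
\begin{equation}\label{equi}
\la\<(A-\bar A)v,v\>=o(n),\qquad\la\<(A-\bar A)\tilde v,\tilde v\>=o(n).
\end{equation}

\smallskip
{\it (c) Conclusion.} The operator $\Phi^*M^*AM^*\Phi$ is diagonal, so Lemma \ref{green} (iv) gives $\la\<Av,\tilde v\>=o(n)$. This and \eqref{equi} also hold when $A$ is a radial cutoff. Letting the cutoff increase to $1$, we get $\la\<v,\tilde v\>=o(n)$.

Now \eqref{dec} gives $\la\|u\|^2=(n-1)/4+o(n)$. Hence $n$ is bounded and $\la\<(A-\bar A)u,u\>\to0$. Moreover, \eqref{dec} gives $\|u\|_\X\prec\|y\|+\|\tilde y\|+\|F\|_{\X'}\prec1$. So $\eta\|u\|_\X^2\to0$ and $\<Bu,u\>\to\kappa$. This contradiction proves \eqref{free}.

\step3 We return to Gaussian variables, by means of \cite[Thm.~2.1]{BBH}. That theorem concerns self-adjoint $D\times D$ matrices $X=B_0+\sum\xi_iB_i$. Let $\sigma^2=\|\sum_{i\ge1}B_i^2\|$, and let $\mathsf v^2$ be the norm of the Gram matrix $(\Tr B_iB_j)_{i,j\ge1}$. With probability at least $1-e^{-\ell^2}$, the spectrum of $X$ lies within distance
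$$C\big((\sigma\mathsf v)^{1/2}(\log D)^{3/4}+\mathsf v\ell\big)$$
of the spectrum of $B_0+\sum B_i\otimes(l_i+l_i^*)$.

We may apply this, with $D\le\la^C$, to operators on a Hilbert space, provided that $\|B_0\|\le\la$ and the ranges of the other $B_i$ span a space of dimension at most $\la^C$. Indeed, round the spectrum of $B_0$ to multiples of $1/\la$. Then this space generates an invariant subspace of polynomial dimension, and the two models agree on its complement.

Identify $\X'$ with $\X$. For the operators $N_Q$ we have $\sigma\prec1$, as in Step 1. Their Gram matrix is
$$\mathcal G_{QQ'}=\gamma_Q^{1/2}s_Q\,\gamma_{Q'}^{1/2}s_{Q'}\,|\<\delta_Q,\delta_{Q'}\>_{\X'}|^2 .$$
The inner product here is the mean over $Q'$ of a function $u_Q$ with $\|u_Q\|_\X\prec1$. By Lemma \ref{wall} (iv), $\int_Z|u_Q|^4\le\|u_Q\|\,\|u_Q\|_{L^6(Z)}^3\prec\la^{-3/2+Ca}$. Hence $\sum_{Q'}\mathcal G_{QQ'}^2\prec s_Q^2\la^{1/2+Ca}$.

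Let $\Pi$ be the spectral projection of $\mathcal G$ on $(\la^{-1/8},\infty)$. The variable $(\Pi\xi)_Q$ has variance $\Pi_{QQ}\prec s_Q^2\la^{3/4+Ca}$. So
$$\Big\|\sum_Q(\Pi\xi)_QN_Q\Big\|\le\la^{-1}\max_Q\gamma_Q^{1/2}s_Q^{-1}|(\Pi\xi)_Q|\prec\la^{-1/8+Ca},$$
both with the required probability and in mean square. The free analogue of this sum has norm at most twice its parameter $\sigma$, so it is negligible too. The remaining noise $\sum((1-\Pi)\xi)_QN_Q$ has $\mathsf v\le\la^{-1/16}$.

We finish with a linearization, as in \cite{HT, BBH}. Choose an operator $R$ with $\|RF\|^2=C_*\|F\|_\Y^2$; its norm is $O(1/\eta)$. Let $\Xi$ be the column with entries $R(H-\la^2)$ and $(B+3)^{1/2}$, and let $\mathbf\Xi$ be the same column with $\mathbf H$ in place of $H-\la^2$. Since $\|B\|\le2$, we have $\Xi^*\Xi\ge1$. By \eqref{free}, $\mathbf\Xi^*\mathbf\Xi\ge3+\eta$.

Apply the theorem to $\left(\begin{smallmatrix}0&\Xi^*\\ \Xi&0\end{smallmatrix}\right)$, after removing the negligible terms found above and in \eqref{red}. With the required probability, its spectrum lies within $\eta^2$ of that of the free version, which avoids $\{0<|z|<\sqrt{3+\eta}\}$. Hence $\Xi^*\Xi\ge3$. This means that $\<Bu,u\>+C_*\|(H-\la^2)u\|_\Y^2\ge0$ for all $u$, and \eqref{goal} follows.
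\end{proof}

\section{Cantor sets in place of a potential}\label{s8}

Small holes imitate a potential only up to some frequency. Beyond it, round holes would become obstacles and could trap rays. We use Cantor sets that scatter weakly at all frequencies.

For large $L$, let $L_k=(3/2)^kL$. Start with a segment of length $e^{-L}$. Replace each segment of generation $k$ by its two end segments of length $e^{-L_{k+1}}$, and let $\mathcal C(L)$ be the limit. This set has Hausdorff dimension zero. On it, the logarithmic potential of its natural measure is $\sum_k2^{-k-1}L_k+O(1)=2L+O(1)$. So its capacity relative to a concentric disc of diameter $\varrho\gg e^{-L}$ is $2\pi/(2L+\log\varrho+O(1))$.

\begin{proof}[Proof of Proposition \ref{p3}]
\step1 We construct $K$. Choose $j_1$ so that $\A_j\subset\{r>1-\eps\}$ for $j\ge j_1$. We will define compact sets $K_j\subset\A_j$ for $j\ge j_1$. Let $H_j=-\Delta+V\one_{\{W\ge e^{j+1}\}}$, with the Dirichlet condition on $\partial\D$ and on $\bigcup_{i\le j}K_i$. We want
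\begin{equation}\label{res}
\|(H_j+1)^{-1}-(H_{j-1}+1)^{-1}\|\le e^{-100j}.
\end{equation}

Choose a finite union $O$ of closed grid squares in the interior of $\A_j$, which covers most of $\A_j$. By Sobolev's inequality, deleting $V$ on $\A_j\setminus O$ changes the resolvent of $H_{j-1}$ as little as we like. Assume that this has been done. Divide $O$ into squares $Q$ of side $\varrho$. At the center of each, put a copy of $\mathcal C(L)$ with $L=\pi/\int_QV$. Let $K_j$ be the union of these copies.

We verify \eqref{res} for small $\varrho$ by the method of \cite{CM}. Let $\varphi$ be the sum of the capacitary potentials of the Cantor sets in the discs inscribed in the squares. Their capacities are $(1+o(1))\int_QV$. As $\varrho\to0$, we have $\varphi\to0$ in $L^3$ and $\nabla\varphi\to0$ in $L^{3/2}$.

Let $u=(H_j+1)^{-1}f$ and $v=(H_{j-1}+1)^{-1}g$ for real unit vectors $f,g$. Near $O$, $u$ is bounded in $H^1$ and $v$ in $H^2$. Test the first equation with $(1-\varphi)v$ and the second with $u$. This gives
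$$\<f,v\>-\<u,g\>=-\int\nabla\varphi\cdot\nabla(uv)-\int_OVuv+o(1).$$
The function $uv$ vanishes quasi-everywhere on $K_j$. So the first term on the right is the sum of the capacities times weighted means of $uv$ over the inscribed circles, with bounded weights. Since $uv$ is bounded in $W^{1,1}$, the right side tends to $0$ uniformly. We fix $\varrho=\varrho_j$ so small that \eqref{res} holds, and that $L\ge e^j$ and $e^{-L/2}<\varrho/4$ in every square.

Let $K=\bigcup_jK_j$ and $\Omega=\D\setminus K$. The set $K$ is closed in $\D$ and has dimension zero, so $\Omega$ is open and connected. The kernels of $(H_j+1)^{-1}$ and $(1-\Delta_\Omega)^{-1}$ both lie between the Dirichlet resolvent kernels of $\Omega\cap\{W<e^{j+1}\}$ and $\D\setminus\bigcup_{i\le j}K_i$. By the maximum principle, the difference of the last two tends to $0$ as an operator on $L^\infty$, and hence on $L^2$. So \eqref{res} gives
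\begin{equation}\label{res2}
\|(H_j+1)^{-1}-(1-\Delta_\Omega)^{-1}\|\le e^{-100j}.
\end{equation}

\step2 Given $\la$, let $j_0=\lfloor\ell/10\rfloor$ and $K'=\bigcup_{j\le j_0}K_j$. We show that $K'$ is thin at the scale of the wavelength.

For each copy of $\mathcal C(L)$ in $K'$, let $k$ be the first generation with $L_k\ge\ell^2$. Around each segment of this generation take the logarithmic cutoff that falls from $1$ to $0$ between the radii $e^{-L_k}$ and $e^{-L_k/2}$. Its Dirichlet energy is $4\pi/L_k$. Let $\zeta$ be the maximum of all these cutoffs. Then $\zeta=1$ near $K'$. The energy of $\zeta$ in a square $Q$ is at most $(4\pi/L)(4/3)^k\lesssim\ell^2\int_QV$. The support of $\zeta$ has area $O(\la^{-\infty})$. We claim that for $j\le j_0$,
\begin{equation}\label{schur}
\sigma_j^2:=\sup_x\int_{\A_j}(1+\la|x-y|)^{-1/2}|\nabla\zeta(y)|^2dy\lesssim(e^j+\ell)^{-1/8}.
\end{equation}

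The total energy is $\prec\la^{1/10}$, so the range $|x-y|>\la^{-1/2}$ contributes $O(\la^{-1/8})$. Consider the remaining disc. If $\varrho_j\le\la^{-1/8}$, the squares meeting it have area $O(\la^{-1/4})$ and again contribute $O(\la^{-1/8})$. Otherwise it meets at most four squares. A square with $k=0$ contributes at most $4\pi/L$, and $L\ge\max(e^j,\ell^2)$. If $k\ge1$ then $e^j\le\ell^2$. The relevant segments lie in one segment of the first generation $i$ with $L_i\ge\ell/3$. Their number is at most $2^{k-i}\lesssim\ell^{1.71}$, so they contribute $O(\ell^{-0.29})$. This proves \eqref{schur}. Consequently, for every fixed $C$,
\begin{equation}\label{sum}
\sum_{j\le j_0}j^C\sigma_j\to0\qquad\text{as }\la\to\infty .
\end{equation}

\step3 We remove $K'$ from a quasimode. Let $\|u\|=1$ and $\|(\Delta_\Omega+\la^2)u\|=o(\la)$. Put $u_1=(H_{j_0}+1)^{-1}(1-\Delta_\Omega)u$. By \eqref{res2}, $\|u_1-u\|=O(\la^{-8})$ and $\|(H_{j_0}-\la^2)u_1\|=o(\la)$. The potential missing from $H_{j_0}$ is $O(\la^{1/10})$. So, in the sense of distributions on $\D$,
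$$(-\Delta+V-\la^2)u_1=f-\nu,\qquad\|f\|=o(\la),$$
where $\nu\in H^{-1}$ is supported on $K'$ and $\<\nu,u_1\>=0$.

Let $v=R_0\nu$ and $N^2=\<\nu,v\>=\|\nabla v\|^2+\la^2\|v\|^2$. Put $\nu_j=\one_{\A_j}\nabla\zeta\cdot\nabla v$. Since $\nu=\zeta\nu$, we have $\nu-\sum_j\nu_j=\la^2\zeta v-\operatorname{div}(\zeta\nabla v)$. The support of $\zeta$ is tiny, so
\begin{equation}\label{tiny}
\Big\|\nu-\sum_j\nu_j\Big\|_{H^{-2}}=O(\la^{-\infty})N .
\end{equation}

Let $R=(-\Delta-\la^2-i\la)^{-1}$ in the plane and $h_j=(R-R_0)\nu_j=(2\la^2+i\la)R_0R\nu_j$. The kernels of $R-R_0$ and of $\Im R=\la RR^*$ are $O((1+\la|x-y|)^{-1/2})$. By Schur's test and \eqref{schur},
\begin{equation}\label{hj}
\|R^*\nu_j\|+\|h_j\|+\la^{-1}\|\nabla h_j\|\lesssim\la^{-1/2}\sigma_jN,\qquad\int|\nu_i||h_j|\lesssim\sigma_i\sigma_jN^2 .
\end{equation}
Let $\chi_j$ be a cutoff equal to $1$ on $\{W\le e^{j+2}\}$ and supported in $\{W\le e^{j+3}\}$, with first and second derivatives $O(j^C)$. Define
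$$u'=u_1+\chi_{j_0}v+\sum_{j\le j_0}\chi_jh_j .$$
We have
$$(-\Delta-\la^2-i\la)v=\nu-(2\la^2+i\la)R_0\nu,\qquad(-\Delta-\la^2-i\la)h_j=(2\la^2+i\la)R_0\nu_j .$$
The kernel of $R_0$ decays exponentially at the scale $1/\la$. So \eqref{sum}--\eqref{hj} show that $u'$ is in the domain of $-\Delta+V$ and
\begin{equation}\label{fin}
\|u'-u_1\|=o(\la^{-1/2}N),\qquad\|(-\Delta+V-\la^2)u'\|=o(\la+\la^{1/2}N).
\end{equation}

It remains to bound $N$. Since $\<\nu,u_1\>=0$, we have $N^2=\<\nu,u'\>-\sum_j\<\nu,\chi_jh_j\>$. By \eqref{tiny} we may replace $\nu$ by $\sum_i\nu_i$ on the right, at the cost $O(\la^{-\infty})(N+N^2)$. The second term is then $o(N^2)$ by \eqref{hj}. For the first, \eqref{hj} and \eqref{fin} give
$$|\<\nu_i,u'\>|=|\<R^*\nu_i,(-\Delta-\la^2-i\la)\chi_iu'\>|\lesssim i^C\sigma_i(\la^{1/2}N+N^2).$$
By \eqref{sum}, $N^2=o(\la^{1/2}N+N^2)$, so $N=o(\la^{1/2})$. Now \eqref{fin} shows that $u'/\|u'\|$ is the required quasimode.
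\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $V$ from Proposition \ref{p2} and $K$ from Proposition \ref{p3}. Every quasimode sequence of $-\Delta_\Omega$ is within $o(1)$ of a sequence that equidistributes. This proves (iii), and Proposition \ref{p1} gives (i) and (ii).
\end{proof}

\end{document}
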